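\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}\newcommand{\LL}{\mathbb L}\newcommand{\TT}{\mathbb T}
\newcommand{\MM}{\mathbb M}\newcommand{\KK}{\mathbb K}\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}\newcommand{\G}{\mathcal G}\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\disc}{disc}
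\DeclareMathOperator*{\Avg}{Avg}

\begin{document}
\title[Selmer groups in wild abelian extensions]{Selmer groups and class groups in wild abelian extensions of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any finite abelian $p$-group and let $q$ be a large fixed power of $p$. We determine the average size of the Selmer groups of the twists of a finite Galois module by the $G$-extensions of $\F_q(x)$, ordered by conductor. We deduce the Cohen--Lenstra--Martinet moments for these extensions and the Poonen--Rains moments for quadratic twists in characteristic $2$. We also prove Malle's conjecture, with its leading constant, for a family of wild Frobenius groups. The main tool is a cohomological vanishing theorem in a linear range, proved without lifting to characteristic zero.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

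\section{Introduction}
Malle's conjecture \cite{Mal} predicts the number of extensions of a global field with a given Galois group. The heuristics of Cohen, Lenstra and Martinet predict the distribution of their class groups. Over $\F_q(x)$ with $q$ large, much of both is now known \cite{EVW,LL1,LL2}, provided that the characteristic $p$ does not divide the order of the group. For abelian groups of order divisible by $p$, He \cite{He} has recently counted the extensions by conductor and expressed the leading constant as a Tamagawa volume. One of his aims was to guide a wild version of the conjecture of Loughran and Santens \cite{LS}.

In this paper we determine the statistics of class groups and Selmer groups in these wild families, and we compute the leading constant for some non-abelian wild groups.

Let $k=\F_q(x)$, with absolute Galois group $\Gamma_k$, and let $G$ be a non-trivial finite abelian $p$-group. Let $H$ be a finite $(\Gamma_k\times G)$-module with $p\nmid|H|$ and $H^G=0$. A homomorphism $\varphi:\Gamma_k\to G$ defines a twisted $\Gamma_k$-module $H_\varphi$, and we put
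\[
\Sel(H_\varphi)=\ker\Big(H^1(k,H_\varphi)\to\prod_vH^1(I_v,H_\varphi)\Big),
\]
where $I_v$ is the inertia group at $v$.

A \emph{geometric submodule} of $H$ is a subgroup stable under $G$ and under the Galois group of $\overline\F_q(x)$. We call $H$ \emph{admissible} if $N_\varphi^{I_v}\to(N/N')_\varphi^{I_v}$ is surjective for all $\varphi$, all $v$ and all geometric submodules $N'\subseteq N$. This holds if $H$ is geometrically semisimple, or if each $I_v$ acts through a group of order prime to $|H|$. In particular $H$ may be wildly ramified.

We call $\varphi$ \emph{regular} if it is surjective on the subgroup of $\Gamma_{\overline\F_q(x)}$ acting trivially on $H$. Almost all $\varphi$ are regular. Let $\mathcal E(M)$ be the set of regular $\varphi$ whose conductor has degree at most $M$. Let $\Alt(H)$ be the group of alternating pairings $H\times H\to\bar k^*$ which are $G$-invariant and $\Gamma_k$-equivariant.

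\begin{theorem}\label{main}
There is a constant $q_0$, depending only on $G$ and $|H|$, such that if $q\ge q_0$ and $H$ is admissible, then
\[
\Avg_{\varphi\in\mathcal E(M)}|\Sel(H_\varphi)|=\sum_{N\subseteq H}|\Alt(N)|+O(1/M)\qquad\text{as }M\to\infty .
\]
The sum runs over the $(\Gamma_k\times G)$-submodules of $H$.
\end{theorem}

For trivial Galois action this gives the moments of the class groups $\Pic^0(k_\varphi)$ of the fields $k_\varphi$ cut out by $\varphi$. They are those of Sawin and Wood \cite[Conj.~1.1]{SW} with no infinite places.

\begin{theorem}\label{class}
Let $H$ be a finite $G$-module with $p\nmid|H|$ and $H^G=0$. If $q$ is large in terms of $G$ and $H$, then
\[
\lim_{M\to\infty}\Avg_{\varphi\in\mathcal E(M)}|\Sur_G(\Pic^0(k_\varphi),H)|=\big|(\textstyle\bigwedge^2H)^G[q-1]\big| .
\]
\end{theorem}

For elliptic curves we obtain the moments predicted in \cite{BKLPR}.

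\begin{theorem}\label{elliptic}
Let $p=2$ and let $E/k$ be an elliptic curve. Let $n$ be prime to $6$ and to the order of every pole of $j(E)$, and assume that the geometric Galois group acts on $E[n]$ as $\mathrm{SL}_2(\Z/n)$. Let $A$ be a finite abelian group killed by $n$. If $q$ is large in terms of $A$, then the quadratic twists $E_\varphi$ satisfy
\[
\lim_{M\to\infty}\Avg_{\varphi\in\mathcal E(M)}|\Sur(\Sel_n(E_\varphi),A)|=|\mathrm{Sym}^2A| .
\]
In particular the average of $|\Sel_n(E_\varphi)|$ is $\sum_{d\mid n}d$ for large $q$.
\end{theorem}

Now let $H\ne0$ be a finite $C_p$-module with $H^{C_p}=0$, and let the Frobenius group $\mathbf G=H\rtimes C_p$ act on the set $H$. Its elements of order $p$ have index $\iota=(|H|-1)(p-1)/p$. For $\omega\in\Alt(H)$ put $\mathbf G_\omega=\rad(\omega)\rtimes C_p\subseteq\mathbf G$ and
\[
\mathcal D_\omega(s)=\prod_v\frac1{|\mathbf G_\omega|}\sum_{\chi\in\Hom(\Gamma_{k_v},\mathbf G_\omega)}|\disc\chi|^{-s}.
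\]
Here $|\disc\chi|$ is the norm of the discriminant of the \'etale algebra of degree $|H|$ defined by $\chi$.

\begin{theorem}\label{malle}
Assume that every prime factor of $|H|$ exceeds $p$, and that $q$ is large in terms of $\mathbf G$. Then there is $\eta>0$ such that
\[
\sum_{\chi\in\Sur(\Gamma_k,\mathbf G)}|\disc\chi|^{-s}\ -\ |\mathbf G|\sum_{\omega\in\Alt(H)}\mathcal D_\omega(s)
\]
extends holomorphically to $\operatorname{Re}(s)>1/\iota-\eta$. Each $\mathcal D_\omega$ has a pole of order $p-1$ at $s=1/\iota$ with positive leading coefficient. In particular there are $\asymp X^{1/\iota}(\log X)^{p-2}$ such extensions of discriminant at most $X$.
\end{theorem}

\begin{remark}
The term $\omega=0$ gives the analogue for $B\mathbf G$ of the Tamagawa volume in \cite[\S6]{He}. The other terms show that this volume alone is not the leading constant for wild groups in general. They play the part of the Brauer group in \cite{LS}.

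As in the tame case, $q_0$ grows with $H$. For a fixed $q$ we therefore obtain finitely many moments, and not the whole distribution.
\end{remark}

\subsection{Outline of the proof}
The covers with $n$ branch points of a fixed wild type are parametrised by an open subset $U_n$ of a weighted projective space. Functions on $H^1$ of the twisted module form a local system $V$ on $U_n$, acted on by a Heisenberg group. The expected main terms come from a subsheaf $V^t$ indexed by the Lagrangians of $H\oplus H^\vee$. We prove that $H^i(U_n,V/V^t)=0$ for $i$ up to a constant times $n$ (Theorem~\ref{vanishing}).

In the tame case such results are proved over $\mathbb C$. That route is closed here, since the covers do not lift to characteristic zero in general. Instead we shrink wild branch points until they become tame marked points. A Lefschetz theorem shows that a class of lowest degree survives the shrinking of a bounded cluster (\S4). The Fourier transform shows that it survives with sufficiently large monodromy at the new marked points. Once there are many such points, their motion along the curve kills the class (\S3). In \S5 we turn the vanishing into a point count, and in \S6 we sum over ramification types.

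\subsection{Existing results}
When $p$ is prime to the order of the group, the Cohen--Lenstra--Martinet moments for large fixed $q$ are due to Landesman and Levy \cite{LL1,LL2}, after Ellenberg, Venkatesh and Westerland \cite{EVW}. See also Ma \cite{Ma}. Selmer groups of quadratic twists in odd characteristic are treated in \cite{EL,LL3}. These works rest on the topology of complex Hurwitz spaces.

In the wild case, abelian extensions are counted in \cite{Lag,DY,He,Gun}, two-step nilpotent $p$-extensions in \cite{GS}, and certain Frobenius extensions of local fields in \cite{KM}. Extensions of degree at most five are accessible by parametrisation \cite{BSW}. Beyond such small cases, we know of no published result for fixed $q$ on the moments of the prime-to-$p$ part of class groups in wild families.

Several of our tools have older sources. The induction on the degree is the usual one in homological stability, as in \cite{EVW}. The cubes in \S4 are modelled on those of Goodwillie and Weiss \cite{GW}. Lagrangians index invariants of Weil representations as in \cite{NRS}. Homological vanishing for local systems on tame configuration spaces is studied in \cite{ES}.

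\subsection{Notations and Conventions}
Cohomology is \'etale, with torsion coefficients of order prime to $p$ until \S5. We use the middle perversity \cite{BBD}. If $\jmath:U\to X$ is an open immersion, $U$ is smooth of dimension $d$ and $\G$ is lisse, then $R\jmath_*\G\in{}^pD^{\ge d}$. We write $|\varphi|$ for the degree of the conductor of $\varphi$, and $q_v=q^{\deg v}$.

\section{Families of Artin--Schreier--Witt twists}
In \S\S2--4 we work over an algebraically closed field $\kappa$ of characteristic $p$. We fix $j\ge2$, a non-trivial group $G=\prod_i\Z/p^{e_i}$ with all $p^{e_i-1}<j$, and an integer $\nu$ prime to $p$. Put $R=(\Z/\nu)[G]/(\sum_{\sigma\in G}\sigma)$. Then $R$-modules are the $(\Z/\nu)[G]$-modules without $G$-invariants.

\subsection{Parameter spaces}
Let $\mathbf W=\prod_iW_{e_i}$ be the product of truncated Witt groups. The Lang isogeny attaches a $G$-torsor to each $f\in\mathbf W(\kappa(x))$, additively in $f$. For $0\le l<e_i$ put $d_{il}=\lfloor(j-1)/p^{e_i-1-l}\rfloor\ge1$. For an effective divisor $D$ on $\PP^1$, let $\mathbf W(D)$ be the set of $f$ with $f_{il}\in H^0(\mathcal O(d_{il}D))$. It is a group because $d_{i,l+1}\ge pd_{il}$.

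Let $P_n$ be the weighted projective space of binary forms $h$, of degree $n$ and weight $1$, and $g_{il}$, of degree $nd_{il}$ and weight $d_{il}$. The open set $P_n^\circ=\{h\ne0\}$ is smooth. Through $f_{il}=g_{il}/h^{d_{il}}$ it classifies pairs $(D,f)$ with $\deg D=n$ and $f\in\mathbf W(D)$. Let $A_n\subset P_n^\circ$ be given by $D\subset\A^1$ and $f(\infty)=0$. By partial fractions, applied to one Witt coordinate at a time, addition
\begin{equation}\label{add}
P^\circ_{n_0}\times A_{n_1}\times\dots\times A_{n_r}\to P^\circ_{n_0+\dots+n_r}
\end{equation}
is \'etale where the divisors are pairwise disjoint.

We call $f$ \emph{generic} at a simple point of $D$ if every non-trivial character of $G$ has the largest possible Swan conductor there. These conductors are positive. Genericity is a dense open condition, by semicontinuity \cite{Lau}. Let $A_n'\subset A_n$ be the locus where $D$ is reduced and $f$ is generic along $D$.

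Let $\Sigma\subset\PP^1$ be finite and $C=\PP^1\setminus\Sigma$. Let $U_n\subset P_n^\circ$ be the locus where $D$ is reduced, $D\subset C$ and $f$ is generic along $D$. For a lisse sheaf $N$ of finite $R$-modules on $C$, let $N_f$ be its twist by $f$, extended by zero from $C\setminus D$. Put
\[
\LL(N)=H^1(\PP^1,N_f).
\]
The Swan conductors are constant, so $\LL(N)$ is lisse on $U_n$ \cite{Lau}. For $n\ge1$ the groups $H^0$ and $H^2$ vanish, so the functor $\LL$ is exact.

\subsection{Marked points}
A \emph{configuration} consists of an integer $n\ge1$ and finitely many marked points $s_i\in C\cap\A^1$. Each marked point is either fixed or moving, and carries a \emph{tail} $\tau_i\in A'_{n_i}$ with $n_i\ge1$. If $m'$ points move, let $\U\subset U_n\times\A^{m'}$ be the open set where the $s_i$ are distinct points of $C\setminus D$. We denote the configuration by $\U$ too. Consider
\begin{equation}\label{smoothing}
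f+\sum_i\tau_i\big((x-s_i)/t_i^\nu\big).
\end{equation}
The $i$-th term extends across $t_i=0$ as a point of $A_{n_i}$, with value $(n_is_i,0)$. It also extends across $s_i=\infty$ as a point of $P^\circ_{n_i}$.

Near $t=0$, blowing up the ideals $(x-s_i,t_i^\nu)$ gives a family of nodal curves. When $t_i=0$ the fibre has an extra component carrying $\tau_i$. The sheaf is lisse at the nodes and has constant Swan conductors, so only the nodes contribute vanishing cycles. By the Picard--Lefschetz formula, the monodromy of $\LL(N)$ around $t_i=0$ is the $\nu$-th power of a transvection, and is therefore trivial. By purity $\LL(N)$ extends to a lisse sheaf near $t=0$. We write $\LL(N)$ also for its restriction to $\U=\{t=0\}$.

Restriction of nearby cycles to the extra components gives an exact sequence
\begin{equation}\label{glue}
0\to\LL^\circ(N)\to\LL(N)\to\bigoplus_i\TT_i(N)\to0 .
\end{equation}
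Here $\LL^\circ(N)=H^1_c(C\setminus(D\cup\{s_i\}),N_f)$, and $\TT_i(N)=H^1(\A^1,(N_{f,s_i})_{\tau_i})$. The map to $\TT_i(N)$ is defined along the whole divisor $t_i=0$. The $i$-th node gives the vanishing cycle and residue maps
\[
\delta_i:N_{f,s_i}\to\LL^\circ(N),\qquad\res_i:\LL(N)\to\TT_i(N)\to N_{f,s_i}.
\]
They are adjoint up to sign, and the transvection above is $w\mapsto w\pm\delta_i(\res_iw)$. The maps $\res_i$ are jointly surjective, since $H^2$ of a tail vanishes.

Let $\G$ be lisse on a smooth variety with a normal crossings divisor $\prod t_i=0$. After extracting all roots of the $t_i$ of order prime to $p$, removing the divisor does not change the cohomology of $\G$. So a class on the complement extends uniquely over this root cover, and can be restricted to each stratum. We call this \emph{specialisation}. It is transitive, and it commutes with maps under which the $t_i$ pull back to monomials.

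\subsection{Local product structure}
\begin{lemma}\label{box}
Let $Z_0,\dots,Z_r$ be strict localisations of smooth varieties at closed points, and let $Z$ be that of their product. Take maps $Z_0\to P^\circ_{n_0}$ and $Z_l\to A_{n_l}$ for $l\ge1$, giving pairs $(D_l,f_l)$. Assume that at the closed points $D_0\cup\Sigma,D_1,\dots,D_r$ are pairwise disjoint. Let $Z_l^\circ\subset Z_l$ be dense open sets, and let $Z^\circ\subset Z$ be the inverse image of their product.

If the generic stalk of $H^1(\PP^1,N_{f_0+\dots+f_r})$ extends to a lisse sheaf on $Z^\circ$, then this sheaf comes from a representation of $\prod_l\pi_1(Z_l^\circ)$. Moreover $\pi_1(Z^\circ)$ surjects onto this product.
\end{lemma}
\begin{proof}
The coefficient sheaf is the tensor product over $R$ of $\mathcal F_0=N_{f_0}$ and the flat sheaves $\mathcal F_l=R_{f_l}$. Each $\mathcal F_l$ is lisse outside a subset finite over $Z_l$. By a theorem of Deligne \cite[6.1]{Org}, the nearby cycles of such a sheaf commute with every base change, in particular with $Z\to Z_l$. At each point of the closed fibre at most one $\mathcal F_l$ is not lisse. Hence the nearby cycles of the product, at the generic point of $Z$, are equivariantly the tensor product of those of the $\mathcal F_l$ at the generic points of the $Z_l$. By proper base change, the Galois group of $\kappa(Z)$ acts through the product of the Galois groups of the $\kappa(Z_l)$.

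If $Z_l'\to Z_l$ are connected finite normal covers, then the base change of $\prod Z_l'$ to $Z$ is normal and local, hence irreducible. So the map to the product of Galois groups is surjective. The same argument in codimension one shows that the inertia group of a prime divisor of $Z_l^\circ$ is the image of an inertia group of $Z^\circ$. It therefore acts trivially, and we conclude by purity.
\end{proof}

For a configuration we apply the lemma with the parameters $t_i$ included in the $Z_l$, and then set $t_i=0$.

Fix a configuration $\U$ and a tail $\tau\in A'_K$. Fix distinct points $x_1,\dots,x_r\in C\cap\A^1$ other than the fixed marked points, with $rK<n$. For $S\subseteq[r]=\{1,\dots,r\}$, define $\U_S$ by replacing $n$ with $n-K|S|$ and adding the fixed marked points $x_l$, $l\in S$, with tail $\tau$.

Put $X_S=P_{n-K|S|}\times\A^{m'}$. It embeds linearly in $X=X_\emptyset$ by $(D,f)\mapsto(D+K\sum_{l\in S}x_l,f)$. Let $O_S\subseteq X_S$ be the open set where, for all $l\in S$, we have $h(x_l)\ne0$ and no moving point equals $x_l$. It is affine if $S\ne\emptyset$.

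Let $\bar\eta$ be a geometric generic point of the henselisation of $\A^1_u$ at $0$. For $S\neq\emptyset$ the \emph{tube} $\T_S$ is the inverse image of $\U_S\times\bar\eta$ in the henselisation of $O_S\times\A^1_u$ along $u=0$. We put $\T_\emptyset=\U\times\bar\eta$. Adding the vectors $\tau((x-x_l)/u^\nu)$ defines compatible maps $\T_{S'}\to\T_S$ for $S\subseteq S'$. For affine $O$ \'etale over $X$, we define $\T_S(O)$ in the same way from $O\times_XO_S$.

\begin{lemma}\label{tube}
\begin{enumerate}
\item For $\G$ lisse on $\U_S$, pullback gives $R\Gamma(\U_S,\G)=R\Gamma(\T_S,\G)$ and $R\Gamma(O\times_X\U_S,\G)=R\Gamma(\T_S(O),\G)$.
\item On $\T_S$, the pullbacks of the sheaves $\LL(N)$ of $\U$ and of $\U_S$ are canonically isomorphic, compatibly with the maps between tubes.
\end{enumerate}
\end{lemma}
\begin{proof}
By Gabber's theorem \cite{Gab}, the cohomology of an affine henselian pair is that of its closed part. So the tube computes the cohomology of the nearby cycles of the constant family $R\jmath_*\G$, where $\jmath:\U_S\to O_S$. These nearby cycles are $R\jmath_*\G$ itself, which proves (1).

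For (2), give each $l\in S$ its own parameter $u_l$. Apply Lemma~\ref{box} at a point of $O_S\times0$, taking for $Z_l=Z_l^\circ$ the strictly local $u_l$-line. Locally on $O_S\times0$, the sheaf is then pulled back from $\U_S$. So there is locally a unique isomorphism between the two sheaves which is the identity on $u=0$. Gabber's theorem for sheaves of sets, applied to the direct image of the sheaf of isomorphisms, extends it to the henselisation. Compatibility follows from uniqueness. Now set $u_l=u$.
\end{proof}

\subsection{A Lefschetz lemma}
\begin{lemma}\label{lef}
Let $P$ be projective, let $P'\subseteq P$ be the zero locus of $c$ sections of ample line bundles, and let $B$ be a variety. If $\K\in{}^pD^{\ge a}(P\times B)$, then $\K|_{P'\times B}\in{}^pD^{\ge a-c}$. The fibre of $R\Gamma(P\times B,\K)\to R\Gamma(P'\times B,\K)$ lies in degrees $\ge a-c+1-\dim B$.
\end{lemma}
\begin{proof}
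By induction we may take $c=1$. Restriction to a Cartier divisor has perverse amplitude $[-1,0]$. The projection $\pi:(P\setminus P')\times B\to B$ is affine, so $R\pi_!$ is left $t$-exact \cite[4.1]{BBD}. Finally ${}^pD^{\ge a}(B)\subseteq D^{\ge a-\dim B}(B)$.
\end{proof}

\section{The Heisenberg representation}
In this section we define the local system $V$ and study its monodromy near marked points.

\subsection{Tautological vectors}
Let $H$ be a lisse sheaf of finite $R$-modules on $C$. Put $H^\vee=\Hom(H,\mu_\nu)$ and $Q=H\oplus H^\vee$, and identify $\mu_\nu$ with $\Z/\nu$. Give $Q$ the symmetric form
\[
((h,\eta),(h',\eta'))=\eta(h')+\eta'(h).
\]
A \emph{Lagrangian} is a lisse $R$-subsheaf $\Lambda\subseteq Q$ with $\Lambda=\Lambda^\perp$. We write $|Q|$ for the order of a stalk, and put $K=|Q|+2$.

On a configuration $\U$, let $\mathcal A=\LL(H^\vee)^\vee$. Without marked points this is $H^1(C\setminus D,H_f)$. Give $W=\mathcal A\oplus\mathcal A^\vee$ the form $\langle(a,\xi),(a',\xi')\rangle=\xi'(a)-\xi(a')$. The natural map $\LL(Q)\to W$ takes the cup product to this form. Dual to $\LL^\circ(Q)\to W$ is the restriction map
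\[
W\to H^1(C\setminus(D\cup\{s_i\}),Q_f),
\]
through which the residues extend to $W$.

Choose a prime $\ell$ dividing neither $p\nu$ nor the orders of the automorphism groups of the stalks of $\LL(Q)$ and $Q$. The same $\ell$ works for all specialisations of $\U$. Let $\KK=\overline\F_\ell$, and let $V$ be the sheaf of functions $\mathcal A\to\KK$. All monodromy representations below are semisimple.

Let $\lambda\mapsto\bar\lambda$ be the involution of $R$ inverting $G$. There is $\lambda\in R$ with $\lambda+\bar\lambda=1$. For $p=2$ take $1/2$. For odd $p$ take $-\sum\sigma$, summed over one element of each pair $\{\sigma,\sigma^{-1}\}$ with $\sigma\ne1$. Fix an injective character $\psi:\Z/\nu\to\KK^*$ and put
\[
(\rho(a,\xi)\phi)(y)=\psi(\xi(y+\lambda a))\,\phi(y+a),\qquad\phi\in V.
\]
Then $\rho(w)\rho(w')=\psi\langle\bar\lambda w,w'\rangle\,\rho(w+w')$. Thus $\rho(w)$ and $\rho(w')$ have commutator $\psi\langle w,w'\rangle$, and $\rho$ is a homomorphism on every isotropic $R$-submodule. The construction is equivariant for monodromy.

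For a Lagrangian $\Lambda$ let $V^\Lambda$ be the subsheaf fixed by $\LL^\circ(\Lambda)$. The \emph{tautological subsheaf} is $V^t=\sum_\Lambda V^\Lambda$. The vector
\[
\theta_\Lambda=\sum_{w\in\LL(\Lambda)}\rho(w)\mathbf 1_0
\]
is fixed by monodromy and by $\LL(\Lambda)$. It is non-zero, because its value at $0$ is the order of a subgroup of $\LL(\Lambda)$.

For any set of marked points, the operators $\rho(\delta_i(\cdot))$ commute. Hence $V=\bigoplus_vV_v$, where $v=(v_i)$ with $v_i\in Q_{f,s_i}$, and $\rho(\delta_i(v'))$ acts on $V_v$ by $\psi((v_i,v'))$. We call the $v_i$ \emph{labels}. The operator $\rho(w)$ shifts $v_i$ by $\pm\res_iw$. By the Stone--von Neumann theorem, $V_v$ is irreducible under those $\rho(w)$ for which these residues vanish. The projectors onto the $V_v$ commute with $\rho(\LL^\circ(Q))$, so they preserve each $V^\Lambda$.

Fix $\tau_0\in A_1'$.

\begin{lemma}\label{direct}
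If $n\ge2^{|Q|}$, then the sum $\sum_\Lambda V^\Lambda$ is direct.
\end{lemma}
\begin{proof}
Fix $\Lambda$. For each $\Lambda'\ne\Lambda$, specialise one pole of $f$ to a new marked point with tail $\tau_0$, and choose $v_{\Lambda'}\in\Lambda'\setminus\Lambda$ at that point. At least one pole remains. Keep the notation $\LL^\circ$ and $V^\Lambda$ for the specialisations of the old sheaves. By \eqref{glue}, $\LL^\circ(N)$ contains the images of the new maps $\delta_{\Lambda'}$, and the new residues are jointly surjective on it.

The operator $\prod_{\Lambda'}(1-\rho(\delta_{\Lambda'}(v_{\Lambda'})))$ therefore kills each $V^{\Lambda'}$. Since $v_{\Lambda'}\notin\Lambda^\perp$, every term of its expansion other than $1$ maps $V^\Lambda$ into a non-trivial eigenspace of $\LL^\circ(\Lambda)$. So it is injective on $V^\Lambda$.
\end{proof}

\subsection{The monodromy of a tail}
Let $s$ be a fixed marked point of $\U$, and let its tail $\tau$ vary in $A_K'$. Let $\widetilde\U\to\U$ be the connected Galois cover trivialising $Q_{f,s}$.

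The monodromy of $\LL(Q)$ on $\widetilde\U\times A_K'$ factors through $\pi_1(\widetilde\U)\times B$, where $B=\pi_1(A'_K)$. Indeed, each outer term of \eqref{glue} is pulled back from one factor. After trivialising these terms by covers of the factors, the remaining monodromy is abelian and killed by $\nu$. The claim follows from the K\"unneth formula for $H^1(-,\Z/\nu)$.

Now specialise $\tau$ to $\sum_{i=1}^K\tau_0((z-z_i)/t_i^\nu)$ with $t_i\to0$, for fixed distinct $z_i\in\A^1$. The $K$ new nodes give maps $\delta_i$ and labels $v_1,\dots,v_K$. Let $e'$ be the projector onto those labels for which $I=\sum Rv_i$ is \emph{coisotropic}, that is, $I^\perp\subseteq I$.

\begin{lemma}\label{cluster}
The projector $e'$ is injective on $(V/V^t)^B$.
\end{lemma}
\begin{proof}
Classes supported on the tail are orthogonal to $\LL^\circ(Q)$, so they act on $V/V^t$. Let $\phi\ne0$ be $B$-invariant. For $i\le K-2$, let $\phi_{i,I}$ be the part of $\phi$ on which $Rv_1+\dots+Rv_i=I$. Suppose that $\phi_{i,I}\ne0$, and that every label $v_{i+1}$ occurring in it lies in $I$. We show that $I$ is coisotropic. The lemma follows, since we can then enlarge $I$ one label at a time until it is coisotropic.

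Let $B_i$ be the monodromy group of the stratum on which the first $i$ poles stay specialised and the others form a general $\tau'\in A'_{K-i}$. It lies in the image of $B$ and fixes $\phi_{i,I}$. By assumption $\phi_{i,I}$ is fixed by $\rho(\delta_{i+1}(I^\perp))$, and hence by its $B_i$-conjugates. Taking commutators, we see that $\delta_{i+1}(I^\perp)$ is orthogonal to these conjugates.

These cup products can be computed in $\MM(Q_{f,s})$, where
\[
\MM(N)=H^1(\PP^1,N_{\tau'})=\MM(R)\otimes_RN
\]
for an $R$-module $N$. As $K-i\ge2$, the residue at the $(i+1)$-th node is surjective on $\MM$. Dually, $\delta_{i+1}:N\to\MM(N)$ is injective for every $N$.

We claim that $B_i$ acts irreducibly on $\MM(R/\mathfrak m)$ for each maximal ideal $\mathfrak m$. The group $G$ acts on $R/\mathfrak m$ by a non-trivial character. Choose a cyclic factor of $G$ on which it has order $p^o>1$, and a pole $b$ of $\tau'$. Add to $\tau'$ the Witt vector whose only non-zero coordinate is $y/(z-b)$, in position $o-1$ of that factor. This twists the rank one sheaf by the Artin--Schreier sheaf of $y/(z-b)$. So on an open subset of the $y$-line, $\MM(R/\mathfrak m)$ is the Fourier transform of a simple perverse sheaf. It is irreducible because the Fourier transform is a $t$-exact equivalence \cite{KL}.

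By Nakayama's lemma, the conjugates of $\delta_{i+1}(1)$ generate $\MM(R)$. Hence those of $\delta_{i+1}(I^\perp)$ generate $\MM(I^\perp)$, and so $\delta_{i+1}(I^\perp)\subseteq\MM(I^\perp)^\perp=\MM(I)$. Injectivity of $\delta_{i+1}$ for $N=Q_{f,s}/I$ gives $I^\perp\subseteq I$.
\end{proof}

\subsection{Moving marked points}
A \emph{packet} is a set of $K$ moving marked points with tail $\tau_0$. From now on the moving points of a configuration are divided into $m$ packets. Let $e$ be the projector onto the part of $V$ on which the labels of every packet generate a coisotropic submodule. Labels at different points lie in different stalks, so we make this precise as follows. A \emph{framing} of a marked point is a lift to the connected Galois cover $Y_f$ trivialising $Q_f$. We require that the labels of each packet generate a coisotropic submodule under the monodromy group $\Pi$ of $Q_f$. This does not depend on the framings. Note that $\Pi$ contains the image of $G$ as a central subgroup, namely as the inertia group at a pole. Put
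\[
\overline V=eV/eV^t .
\]

\begin{proposition}\label{fibre}
If $m\ge c_1(i+1)$, where $c_1=6|Q|^K$, then $H^i(\U,\overline V)=0$.
\end{proposition}
\begin{proof}
Suppose that a lisse sheaf has no cohomology in degrees $\le i$ on the geometric fibres of a smooth map of smooth varieties. Then it has none on the source, by Poincar\'e duality and the Leray spectral sequence with compact supports. So we may fix $f$. We may also frame all moving points, since $\ell\nmid|\Pi|$. The labels are then constant, and we treat one choice of labels at a time.

Put $m_0=3(i+1)$, and select $2m_0$ packets with the same labels $v_1,\dots,v_K$. Whenever convenient we may hold further moving points fixed. Let $Y\subseteq Y_f$ be the complement of the points above $\infty$, $\Sigma$, $D$ and all marked points held fixed. The remaining points range over the space $\mathrm{Conf}$ of tuples $(y_\alpha)$ in $Y$ lying in distinct $\Pi$-orbits. Let $V_v$ be the label space for these points. It suffices to show that $V_v/(V_v\cap V^t)$ has no cohomology on $\mathrm{Conf}$ in degrees $\le i$.

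\emph{Case 1: $(v_a,\sigma v_b)=0$ for all $a,b$ and all $\sigma\in\Pi$.} We let the selected packets move. The $\Pi$-span $\Lambda$ of the $v_a$ is isotropic and coisotropic, so it is a Lagrangian. The labels of $\theta_\Lambda$ lie in $\Lambda$, and $\LL(\Lambda)$ permutes such labels transitively. So the component $\theta_v$ of $\theta_\Lambda$ in $V_v$ is non-zero. It is fixed by monodromy and by $\LL^\circ(\Lambda)$. The space $V_v$ is spanned by the vectors $\rho(w)\theta_v$, where $w\in W$ has zero residue at the moving points.

Such a $w$ restricts to a homomorphism $w:\pi_1(Y)\to Q$. Moving each $y_\alpha$ along a loop $\gamma_\alpha$ changes only the gluing of $w$ at the corresponding node, and changes it by $w(\gamma_\alpha)$. Thus $w$ becomes $w\pm\sum\delta_\alpha(w(\gamma_\alpha))$. Therefore $\rho(w)\theta_v$ spans the exterior product of the rank one sheaves on $Y$ with characters
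\[
\gamma\mapsto\psi(\pm(v_\alpha,w(\gamma))).
\]

Suppose that these characters are trivial on one whole packet. The image of $w$ is $\Pi$-stable, so it lies in $\Lambda^\perp=\Lambda$. Since $G$ is central and has no invariants, $H^1(\Pi,Q/\Lambda)=0$. Hence the restriction of $w$ to the punctured curve vanishes modulo $\Lambda$. So $w$ is orthogonal to $\LL^\circ(\Lambda)$, and $\rho(w)\theta_v\in V^\Lambda$. It follows that $V_v/(V_v\cap V^t)$ is a sum of exterior products with at least $2m_0$ non-trivial factors.

For such a product on $d$ points with at least $d'$ non-trivial factors, we claim that $H_c^*(\mathrm{Conf})$ vanishes above degree $2d-d'/2$. On $Y^d$ it vanishes above degree $2d-d'$, by the K\"unneth formula. The complement of $\mathrm{Conf}$ is stratified by configuration spaces of $d-c$ points, $c\ge1$, with at least $d'-2c$ non-trivial factors. By induction their cohomology vanishes above degree $2d-c-d'/2$, which proves the claim. Poincar\'e duality gives vanishing in degrees below $m_0$.

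\emph{Case 2: $(v_a,\sigma v_b)\ne0$ for some $a,b,\sigma$.} We let $m_0$ points with label $v_a$ move, together with $m_0$ points with label $v_b$ from the other selected packets. Changing the framings of the latter, we may take $\sigma=1$.

When two points $y_\alpha,y_\beta$ collide, the limit curve has a new node, with vanishing cycle $\delta_\alpha+\delta_\beta$. The thicknesses of the two old nodes are divided by $s_\alpha-s_\beta$. So the monodromy around $y_\alpha=y_\beta$ is $T_{\delta_\alpha+\delta_\beta}T_{\delta_\alpha}^{-1}T_{\delta_\beta}^{-1}$, where $T_\delta$ denotes the transvection. By the definition of $\rho$, a transvection with label $(h,\eta)$ acts by $\psi(\pm\eta(h))$, with a universal sign. Hence this monodromy acts on $V_v$ by the scalar $\psi(\pm(v_\alpha,v_\beta))$. It is not $1$ if the two points are of different kinds.

Let $\K$ be the derived direct image of $V_v$ on $\overline Y^{m_0}\times\overline Y^{m_0}$, where $\overline Y$ is the smooth compactification. Choose $r=2i+3$ points of $Y$ in distinct orbits. Let $P'\subset\overline Y^{m_0}$ be the set of tuples containing all of them. It is an intersection of $r$ ample divisors, and has dimension $m_0-r=i$. By Lemma~\ref{lef}, applied to each factor in turn, restriction to $P'\times P'$ is injective on cohomology in degrees $\le i$.

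A point of $P'\times P'$ has only $2i<r$ further coordinates. So one of the $r$ orbits contains exactly one point of each kind, and these two points coincide. By Lemma~\ref{box} and the K\"unneth formula, the non-trivial scalar monodromy around their diagonal makes the stalk of $\K$ vanish. Thus $\K|_{P'\times P'}=0$.
\end{proof}

\section{The vanishing theorem}
We use the tubes of \S2.3. For a cube $(E_S)_{S\subseteq[r]}$ of complexes, let $\Tot E_S$ be the total complex, in which $E_S$ is shifted up by $|S|$.

\subsection{Connectivity of the cube of tubes}
\begin{proposition}\label{cube}
For every lisse subsheaf $\G\subseteq V$ on $\U$, the complex $\Tot R\Gamma(\T_S,\G)$ lies in degrees $\ge\min(r,n-rK+1)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{tube}, $\G|_{\T_S}$ is pulled back from a lisse sheaf $\G_S$ on $\U_S$. The functors $O\mapsto R\Gamma(\T_S(O),\G)$ define a cube of complexes $\K_S$ on $X$. By the same lemma, $\K_S$ is the derived direct image of $\G_S$, and $R\Gamma(X,\K_S)=R\Gamma(\T_S,\G)$. In particular $\K_S\in{}^pD^{\ge\dim X_S}(X_S)$.

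The subvariety $X_{[r]}\subseteq X_S$ is cut out by as many homogeneous equations as its codimension. By Lemma~\ref{lef}, restricting $\K_S$ to $X_{[r]}$ has a fibre in degrees $>\dim P_{n-rK}$, and the restriction lies in ${}^pD^{\ge\dim X_{[r]}}$. The locus $h=0$ has codimension $n-rK+1$ in $X_{[r]}$, so cohomology with support there lies in degrees $\ge n-rK+1$. It therefore suffices to show that the stalk of $\Tot\K_S$ lies in degrees $\ge r$ at each closed point of $X_{[r]}$ with $h\ne0$.

At such a point, \eqref{add} writes $X$ \'etale locally as $\prod_{l=0}^rZ_l$. For $l\ge1$ the factor $Z_l$ parametrises the poles and moving points near $x_l$, and $Z_0$ parametrises the rest. The open set $\U$ is locally a product $\prod Z_l^\circ$. By Lemma~\ref{box} and semisimplicity, $\G$ is locally a direct sum of sheaves $\boxtimes_l\G_l$.

Adding $l$ to $S$ changes only the $l$-th factor. Apply the K\"unneth formulas for direct images and for nearby cycles (see \cite{Ill}). They show that the cube of cohomology groups of the stalks is a direct sum of cubes
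\[
H^*(Z_0^\circ,\G_0)\otimes\bigotimes_{l=1}^r\big(H^*(Z_l^\circ,\G_l)\xrightarrow{\ \partial_l\ }E_l^*\big).
\]
Here $\partial_l$ is restriction to the local tube, which is non-empty. As $Z_l^\circ$ is connected, $\partial_l$ is injective in degree $0$. So each two-term complex has cohomology in total degrees $\ge1$, and their tensor product has cohomology in total degrees $\ge r$. The spectral sequence of the total complex gives the result.
\end{proof}

Let $V_S^t$ and $\overline V_S$ be the sheaves of the configuration $\U_S$. On tubes we have $\LL^\circ_{S'}\subseteq\LL^\circ_S$ for $S\subseteq S'$. Hence $V_S^t\subseteq V_{S'}^t$, and the complexes $R\Gamma(\T_S,\overline V_S)$ form a cube.

\begin{proposition}\label{cube2}
If $n-rK\ge2^{|Q|}$, then $\Tot R\Gamma(\T_S,\overline V_S)$ lies in degrees $\ge\min(r-1,n-rK)$.
\end{proposition}
\begin{proof}
Proposition~\ref{cube} applies to $eV$. It remains to prove the same bound for the sheaves $eV_S^t$. By \eqref{glue}, $eV_S^\Lambda$ is a representation of
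\[
\LL^\circ_\emptyset(\Lambda)/\LL^\circ_S(\Lambda)=\bigoplus_{l\in S}\TT_l(\Lambda).
\]
For $J\subseteq S$ let $V_{\Lambda,J}$ be the part on which $\TT_l(\Lambda)$ has no invariants for $l\in J$, and acts trivially for $l\in S\setminus J$. It is pulled back from a subsheaf of $V$ on $\U_J$ which does not depend on $S$. By Lemma~\ref{direct},
\[
eV_S^t=\bigoplus_\Lambda\bigoplus_{J\subseteq S}V_{\Lambda,J}.
\]
The summand $(\Lambda,J)$ contributes the cube of Proposition~\ref{cube} for $\U_J$ and the points $x_l$, $l\notin J$, shifted up by $|J|$. It lies in degrees $\ge|J|+\min(r-|J|,n-rK+1)$.
\end{proof}

\subsection{The induction}
\begin{theorem}\label{vanishing}
Put $c_2=Kc_1+2K+2^{|Q|}+2$. If $\U$ has $n\ge1$ poles and $m$ packets, and $n+Km\ge c_2(i+1)$, then $H^i(\U,\overline V)=0$. In particular
\[
H^i(U_n,V/V^t)=0\qquad\text{for }n\ge c_2(i+1),
\]
uniformly in $\Sigma$ and in the ramification of $H$.
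\end{theorem}
\begin{proof}
We use induction on $i$, and then on $n$. By Proposition~\ref{fibre} we may assume that $m<c_1(i+1)$. Put $r=i+2$. Then $n-rK\ge2^{|Q|}+i+1$, so Proposition~\ref{cube2} gives $H^i(\Tot R\Gamma(\T_S,\overline V_S))=0$.

In the spectral sequence of this total complex, the differential $d_s$ maps a subgroup of $H^i(\U,\overline V)$ to a subquotient of $\bigoplus_{|S|=s}H^{i-s+1}(\U_S,\overline V_S)$. For $s\ge2$ this group vanishes by induction, because $c_2(s-1)\ge sK$. Hence
\begin{equation}\label{inj}
H^i(\U,\overline V)\to\bigoplus_{l=1}^rH^i(\U_{\{l\}},\overline V_{\{l\}})
\end{equation}
is injective. We show that it is zero.

Let $\alpha\in H^i(\U,eV)$ and fix $l$. Its restriction $\alpha_l$ to the tube is its specialisation at $u=0$. We view $\alpha_l$ in $H^i(\widetilde\U_{\{l\}},V/V^t)$, with the notation of \S3.2. The specialisation can be carried out with $\tau$ varying in $A_K'$. By the K\"unneth formula, $\alpha_l$ therefore lies in
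\[
H^i\big(\widetilde\U_{\{l\}},(V/V^t)^B\big).
\]
It does not depend on $\tau$, and is unchanged when $\tau$ is specialised as in \S3.2.

Let $\U'$ be obtained from $\U$ by replacing $K$ poles with a new packet, and let $e''$ be the projector of that packet. The class $\alpha$ specialises to a class $\alpha'$ on $\U'$. The number $n+Km$ is unchanged, so by induction on $n$ the class $e''\alpha'$ lies in $H^i(\U',V^t)$.

We compare the two specialisations using the family
\[
f+\sum_{a=1}^K\tau_0\Big(\frac{x-x_l-u^\nu z_a}{(ut_a)^\nu}\Big).
\]
Specialising first in $u$ and then in the $t_a$ gives $\alpha_l$. Specialising first in the $t_a$ gives the pullback of $\alpha'$ along $s_a=x_l+u^\nu z_a$. In the limit $u\to0$, the sheaf $\LL^\circ$ of $\U'$ contains that of $\U_{\{l\}}$, so tautological vectors remain tautological. Hence $e''\alpha_l=0$.

A submodule containing a coisotropic one is coisotropic, so $e'=e'e''$, and $e'\alpha_l=0$. By Lemma~\ref{cluster} and semisimplicity, $e':(V/V^t)^B\to V/V^t$ is a split injection of sheaves. Thus $\alpha_l=0$. The cover $\widetilde\U_{\{l\}}\to\U_{\{l\}}$ has degree prime to $\ell$, so \eqref{inj} is zero.
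\end{proof}

\section{Counting points}
We return to $k=\F_q(x)$ and an arbitrary non-trivial $G=\prod_i\Z/p^{e_i}$. By \cite[Prop.~3.6]{He}, the number of characters $\mathcal O_v^*\to G$ with conductor exponent at most $j$ is $q_v^{\sigma(j)}$, where
\[
\sigma(j)=\sum_i\big(j-\lceil j/p^{e_i}\rceil\big).
\]
For $j\ge2$ they take values in $G_j=G[p^{\lceil\log_pj\rceil}]$, and \S2 applies to the pair $(j,G_j)$. By Brylinski \cite{Bry}, they are exactly the characters coming from Witt vectors with pole orders at most $d_{il}$. We call such a character \emph{generic of level $j$} if it comes from a generic vector.

Let $H$ be admissible with $H^{G_j}=0$. Let $\beta:\Gamma_k\to G$ be regular modulo $G_j$. Let $\Sigma$ be a finite set of places containing those where $H$ or $\beta$ ramifies. Let $T\subseteq\Sigma$ be a set of places where both are unramified, with integers $o_v>1$ for $v\in T$.

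For $n\ge1$ let $\mathcal F$ be the set of $\varphi=\beta+\varphi'$, where $\varphi':\Gamma_k\to G_j$ is ramified exactly along a reduced divisor of degree $n$ outside $\Sigma$, and is generic of level $j$ there. Let $X(\varphi)$ be the number of classes in $H^1(k,H_\varphi)$ whose restriction to $I_v$ has order $o_v$ for $v\in T$, and is zero for $v\notin T$. Put
\[
X^0(\varphi)=\sum_{N\subseteq H}\ \sum_{\omega\in\Alt(N)}\ \prod_{v\in T}r_v(\omega,\varphi),
\]
where $r_v(\omega,\varphi)$ is the number of Frobenius-invariant elements of order $o_v$ in $\Hom(I_v,(\rad\omega)_\varphi)$. Finally, let $\Delta$ be the sum of $n$, $\deg\Sigma$, $|\beta|$ and the degree of the discriminant of the splitting field of $H$.

\begin{proposition}\label{count}
There are $c,\epsilon>0$, depending only on $j$, $G$ and $|H|$, such that
\[
\Big|\sum_{\varphi\in\mathcal F}\big(X(\varphi)-X^0(\varphi)\big)\Big|\le c^\Delta q^{(\sigma(j)+1-\epsilon)n+1}.
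\]
\end{proposition}
\begin{proof}
We apply \S\S2--4 to $G_j$ and the sheaf $H_\beta$. By regularity, its $G_j$-stable geometric subsheaves correspond to the geometric submodules of $H$. The map $U_n(\F_q)\to\mathcal F$ is surjective, and its fibres have size $q^{\dim U_n-(\sigma(j)+1)n}/|G_j|$. So we must bound the sum over $U_n(\F_q)$ by $c^\Delta q^{\dim U_n-\epsilon n+1}$. The Grothendieck--Ogg--Shafarevich formula gives $X,X^0\le c^\Delta$, so we may assume that $n\ge c_2$.

\emph{Step 1: the traces.} The sheaves $V$ and $V^\Lambda$ are defined by the same formulas over a finite extension of $\Z_\ell$. By Lemma~\ref{direct} the quotient $V/V^t$ is then free. Hence Theorem~\ref{vanishing} holds with coefficients $\overline{\mathbb Q}_\ell$, which we now use. Let $V'\subseteq V$ be the summand of functions supported on classes satisfying our local conditions. It is stable under $\rho(\LL^\circ(Q))$, and its trace function is $X$. We claim that $V'\cap V^t$ has trace function $X^0$.

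The Lagrangians are the sets $\Lambda=\{(h,\eta):h\in N,\ \eta|_N=\omega(h,\cdot)\}$, where $N$ is a geometric submodule and $\omega$ is a geometrically invariant, $G$-invariant skew form on $N$. Such a form is alternating, because $\omega(h,h)=\omega(\lambda h,h)+\omega(h,\lambda h)=0$.

Invariance under $\LL^\circ(N^\perp)$ means that a function is supported on $H^1(C\setminus D,N_\varphi)$. On such functions $\LL^\circ(N)$ acts by twisted translations. The orbits are indexed by $y\in\bigoplus_{s\in\Sigma}H^1(I_s,N_\varphi)$, where $s$ runs over geometric points. The stabiliser $\bigoplus_sN_\varphi^{I_s}$ acts by pairing with $y$ through $\omega$. So $V^\Lambda$ has one basis vector for each $y$ orthogonal to this stabiliser.

By admissibility and local duality for $N/\rad\omega$, these are the $y\in\bigoplus_sH^1(I_s,(\rad\omega)_\varphi)$. This group injects into $\bigoplus_sH^1(I_s,H_\varphi)$. The basis vector of $y$ takes a constant non-zero value on the classes in $H^1(C\setminus D,(\rad\omega)_\varphi)$ above $y$. We normalise this value to be $1$. Frobenius then permutes the basis vectors as it permutes the triples $(N,\omega,y)$. Counting fixed triples proves the claim.

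By the trace formula, Poincar\'e duality, Theorem~\ref{vanishing} and Deligne's bound on weights,
\begin{equation}\label{eigen}
\sum_{U_n(\F_{q^d})}(X-X^0)=\sum\pm\alpha^d\quad(d\ge1),\qquad|\alpha|\le q^{\dim U_n+1/2-n/(2c_2)}.
\end{equation}

\emph{Step 2: the number of eigenvalues.} Call a function of $d$ \emph{simple} if it is a sum of at most $c^\Delta$ terms $\pm\alpha^d$. Bombieri \cite{Bom} proved that the zeta function of a system of $a$ equations of degree at most $e$ in $b$ variables has total degree at most $(4e+9)^{a+b}$. So the number of $\F_{q^d}$-solutions of $O(\Delta)$ equations of bounded degree in $O(\Delta)$ variables is simple.

Our unknowns will be boundedly many polynomials of degree $O(\Delta)$. Polynomial identities among them are equations of this kind. We may also impose a fixed constructible condition on their Taylor coefficients of bounded order, at every root of a squarefree polynomial $g$ of degree $O(\Delta)$. To do this, factor $g$ according to the locally closed pieces of the condition, and sum over the degrees of the factors. Impose the closed conditions modulo each factor $g'$. Encode the non-vanishing of one of $g_1,\dots,g_s$ by $\sum a_ig_i\equiv1\bmod g'$, which has either $0$ or $q^{d(s-1)\deg g'}$ solutions. The point $\infty$ is treated separately in the same way.

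This describes $U_n$. The triples $(N,\omega,y)$ are points of \'etale algebras of bounded rank, over $\F_q$ and over the reduced divisor $T$, the latter twisted by $f|_T$. Hence $\sum X^0$ is simple.

Let $\Pi_0$ be the image of $\Gamma_k$ in $\Aut(H)$, and put $G'=H\rtimes(\Pi_0\times G)$. A class counted by $X$ is a $G'$-torsor over $k$, with an identification of its quotient by $H$ with the given $(\Pi_0\times G)$-torsor. This object has no automorphisms. The normalisation of $\PP^1$ in it is a bundle of algebras $\mathcal B=\bigoplus\mathcal O(-a_i)$ of rank $|G'|$, with $0\le a_i\ll\Delta$.

For each splitting type, take as unknowns $f$, the multiplication, the $G'$-action and the identification. The identification consists of an equivariant map from the fixed $\Pi_0$-algebra, and an equivariant solution of the Lang equation of $\varphi$. The conditions are as follows:
\begin{itemize}
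\item the polynomial identities defining these structures;
\item $\mathcal B\otimes\mathcal B\to\prod_{G'}\mathcal B$ has non-zero determinant;
\item the discriminant is a non-zero constant times a prescribed power of $h$ times a prescribed form supported on $\Sigma$;
\item above $D\cup\Sigma$ the curve is smooth, and its inertia groups have order $o_v$ at $v\in T$ and are conjugate into $\Pi_0\times G$ elsewhere.
\end{itemize}
All of these are of the allowed kinds, the second by subtraction. Each class is counted $|\Aut(\mathcal B)(\F_{q^d})|$ times, where $\Aut$ refers to the vector bundle. The quotient of $|\mathrm{GL}_{|G'|}(\F_{q^d})|$ by this number is a power of $q^d$ times a polynomial in $q^d$ of bounded size.

So \eqref{eigen}, multiplied by $|\mathrm{GL}_{|G'|}(\F_{q^d})|$, is simple. After cancellation it has at most $c^\Delta$ terms, each at most $q^{|G'|^2}$ times the bound in \eqref{eigen}. Taking $d=1$ proves the proposition with $\epsilon=1/(2c_2)$.
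\end{proof}

\section{Proofs of the main theorems}
\subsection{Local factors}
Order $e_1\ge e_2\ge\cdots$, with $e_2=0$ if $G$ is cyclic. Put $a=p^{-e_1}+\sum_i(1-p^{-e_i})$, as in \cite{Lag,He}. Then
\[
aj-\sigma(j)-1=\big(\lceil j/p^{e_1}\rceil-1\big)+\sum_{i\ge2}\big(\lceil j/p^{e_i}\rceil-j/p^{e_i}\big).
\]
For $j\ge2$ this vanishes on $J=\{2\le j\le p^{e_1}:p^{e_2}\mid j\}$, and is $\gg j$ outside $J$. Put $b=|J|$.

Call a character of $\mathcal O_v^*$ \emph{good} if $H$ is unramified at $v$ and the character is generic of some level $j\in J$. Its conductor exponent is then $j$, since $\sigma(j)>\sigma(j-1)$. Only $O(q_v^{\sigma(j)-1})$ characters of exponent at most $j$ are not generic of level $j$. Hence there is $\eta>0$ such that, for $|u|\le q^{-a+2\eta}$,
\begin{equation}\label{local}
\sum_{\chi\ne0}|u|^{|\chi|}\ll q_v^{-3/4},\qquad\sum_{\chi\ne0\text{ not good}}|u|^{|\chi|}\ll q_v^{-1-\eta}.
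\end{equation}
The second bound is for the places where $H$ is unramified. We take $\eta$ so small that $2\eta\sum_{j\in J}j<\epsilon$, and $q$ so large that $c^2\le q^\eta$. We call a series in $u$ \emph{negligible} if it is holomorphic for $|u|<q^{-a+\eta}$.

Restriction to inertia maps $\Hom(\Gamma_k,G)$ onto $\bigoplus_v\Hom(\mathcal O_v^*,G)$, with kernel of order $|G|$. For $G'\le G$ put $\mathcal D_{G',v}(u)=\sum_{\chi:\mathcal O_v^*\to G'}u^{|\chi|}$ and $\mathcal D_{G'}=\prod_v\mathcal D_{G',v}$. A good character of level $j$ has image $G_j$. By \eqref{local}, $\mathcal D_{G'}$ is therefore the product of
\begin{equation}\label{poles}
\prod_{j\in J,\ G_j\subseteq G'}\big(1-(q^au)^j\big)^{-1}
\end{equation}
and a negligible series which is positive at $u=q^{-a}$.

Since $G_{p^{e_1}}=G$, the $M$-th coefficient of $\mathcal D_{G'}$ is $O(q^{aM}M^{b-2})$ for $G'\ne G$. The non-regular $\varphi$ lie in finitely many cosets of groups $\Hom(\Gamma_k,G')$ with $G'\ne G$. Hence $|\mathcal E(M)|\asymp q^{aM}M^{b-1}$.

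\subsection{Proof of Theorem \ref{main}}
Let $G^1\subsetneq\dots\subsetneq G^g=G$ be the distinct groups $G_j$, $j\in J$, and put $G^0=0$. The quotient $G/G^1$ is cyclic. So if $\varphi$ has a good place and is regular modulo some $G^i\ne G$, then $\varphi$ is regular.

Write $H=\bigoplus_{i=1}^gH_i$, where $H_i\oplus\dots\oplus H_g=H^{G^{i-1}}$. Put $X_i=|\Sel((H_i)_\varphi)|$, and let $\mu(H)=\sum_N|\Alt(N)|$. The summands $H_i$ and their duals involve disjoint sets of characters of $G$, so $\mu$ is multiplicative on them. Define
\[
Z_i(\varphi)=(X_i-\mu(H_i))X_{i+1}\cdots X_g
\]
if $\varphi$ is regular modulo $G^{i-1}$, and $Z_i(\varphi)=0$ otherwise. For regular $\varphi$,
\[
|\Sel(H_\varphi)|-\mu(H)=\sum_i\mu(H_1)\cdots\mu(H_{i-1})Z_i(\varphi).
\]
A non-regular $\varphi$ with $Z_i(\varphi)\ne0$ has no good place. As $Z_i(\varphi)\ll c^{|\varphi|}$, such $\varphi$ contribute a negligible series by \eqref{local}.

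The function $Z_i$ depends only on $\varphi$ modulo $G^{i-1}$. Separating the places with inertia inside $G^{i-1}$ gives
\[
\sum_\varphi Z_i(\varphi)u^{|\varphi|}=\mathcal D_{G^{i-1}}(u)\,B_i(u),\qquad B_i(u)={\sum_\varphi}'Z_i(\varphi)u^{|\varphi|}\prod_{v\text{ ramified}}\mathcal D_{G^{i-1},v}(u)^{-1}.
\]
The primed sum is over those $\varphi$ with no ramified place whose inertia lies in $G^{i-1}$. By \eqref{poles}, the theorem follows once we show that $B_i$ is negligible.

At each good place write $\mathcal D_{G^{i-1},v}^{-1}=1+O(q_v^{-3/4})$, and expand the product. Call the place \emph{free} if the term $1$ is chosen. All other ramified places form the \emph{background}. By \eqref{local}, the sum of the weights of all backgrounds converges absolutely, even with an extra factor $c^2$ for each unit of conductor degree.

Let $n_j$ be the total degree of the free places of level $j$. Terms with all $n_j=0$ are negligible. For the others, choose the least $j$ with $n_j$ maximal, and fix all data except the free places of level $j$. The terms then fall into families $\mathcal F$ as in \S5, with $T=\emptyset$, on which the weight is constant.

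Here $G_j=G^l$ for some $l\ge i$. Regularity and $X_{l+1}\cdots X_g$ are constant on $\mathcal F$. If the family is regular, apply Proposition~\ref{count} to $H_i\oplus\dots\oplus H_l$ and to $H_{i+1}\oplus\dots\oplus H_l$. The main terms cancel, and $\Delta\le2|\varphi|+O(1)$. Since $\sigma(j)+1=aj$, we obtain
\[
\sum_{\varphi\in\mathcal F}Z_i(\varphi)\ll c^{2|\varphi|}q^{(aj-\epsilon)n_j},
\]
where $c$ has been taken large enough to absorb the constant factor $X_{l+1}\cdots X_g$. For $j'\ne j$ there are $O(q^{aj'n_{j'}})$ choices for the free data of level $j'$. So for $|u|\le q^{-a+\eta}$ the regrouped series is dominated by a constant times
\[
\sum_{(n_j)}q^{2\eta\sum_jjn_j-\epsilon\max_jn_j}<\infty .
\]
Thus $B_i$ is negligible. \qed

\subsection{Proof of Theorems \ref{class} and \ref{elliptic}}
A module with trivial Galois action is admissible. By inflation--restriction and class field theory, $\Sel(H_\varphi)=\Hom_G(\Pic^0(k_\varphi),H)$. Also $|\Alt(N)|=|(\bigwedge^2N)^G[q-1]|$. Theorem~\ref{class} follows by M\"obius inversion over the submodules of $H$.

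For Theorem~\ref{elliptic} take $H=E[n]\otimes A$, with $G=\Z/2$ acting by $-1$. Since $\mathrm{SL}_2(\Z/n)$ spans the matrix ring, the geometric submodules are the $E[n]\otimes A'$ with $A'\subseteq A$. The invariant alternating forms on these are the products of the Weil pairing with symmetric forms on $A'$. So $|\Alt(E[n]\otimes A')|=|\mathrm{Sym}^2A'|$.

The geometric component groups of every twist $E_\varphi$ have order prime to $n$. Hence $E_\varphi(k_v^{\mathrm{ur}})$ is $n$-divisible. It follows that $E_\varphi[n]^{I_v}$ is free over $\Z/n$ and that $(E_\varphi[n]\otimes A')^{I_v}=E_\varphi[n]^{I_v}\otimes A'$, so $H$ is admissible. It also follows that the local Kummer images are unramified. Comparing orders, they are the full unramified subgroups. Thus $|\Sel(H_\varphi)|=|\Hom(\Sel_n(E_\varphi),A)|$ for regular $\varphi$, and we conclude by M\"obius inversion. \qed

\subsection{Proof of Theorem \ref{malle}}
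Take $G=C_p$, so that $a=1$ and $J=\{2,\dots,p\}$, and put $u=q^{-\iota s}$. Let $\chi:\Gamma_k\to\mathbf G$ lift $\varphi$. At a ramified place of $\varphi$ we have $H^1(k_v,H_\varphi)=0$, and the discriminant exponent is $\iota$ times the conductor exponent. At another place, with inertia of order $o_v>1$, the exponent is $|H|(1-1/o_v)\ge\iota+1$.

After shrinking $\eta$, these tame places therefore satisfy the second bound of \eqref{local}, and may be placed in the background. In particular the unramified $\varphi$ contribute a negligible series.

For ramified $\varphi$, each class in $H^1(k,H_\varphi)$ gives $|H|$ lifts. They are surjective exactly when the class comes from no proper submodule. Apply Proposition~\ref{count}, M\"obius inversion and the regrouping of \S6.2. Up to a negligible series, the counting series equals
\begin{equation}\label{mainterm}
|H|\sum_{\omega\in\Alt(H)}\ \sum_{T,(o_v)}\ \prod_{v\in T}q_v^{-s|H|(1-1/o_v)}\sum_{\varphi\text{ unramified on }T}u^{|\varphi|}\prod_{v\in T}r_v(\omega,\varphi).
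\end{equation}

The number $r_v(\omega,\varphi)$ depends only on $\varphi(\mathrm{Frob}_v)$. Expand the last product in characters of $\prod_{v\in T}C_p$. A non-trivial character corresponds to a divisor on $T$ which is non-zero modulo $p$. If its degree is prime to $p$, then the sum over $\varphi$ vanishes, by unramified twisting. Otherwise the divisor is congruent modulo $p$ to that of some $g\in k^*\setminus k^{*p}$.

In the latter case reciprocity turns the sum into $p$ times the product over $v\notin T$ of the local Fourier transforms at $g$. The factor at $v$ is $1-u^{2\deg v}$ unless $dg/g$ vanishes at $v$; compare \cite[\S3.3]{He}. The zeros of $dg/g$ have total degree at most $\deg T$. So the product is holomorphic and $O(c^{\deg T})$ for $|u|<q^{-1+\eta}$, and the non-trivial characters contribute a negligible series.

It remains to evaluate the trivial character. Put $N=\rad\omega$. A local character $\varphi_v$ has $|N|\cdot|H^1(I_v,N_\varphi)^{\mathrm{Frob}_v}|$ lifts to $\mathbf G_\omega$. Hence the trivial character contributes $p|H|\sum_\omega\mathcal D_\omega(s)$ to \eqref{mainterm}, as required. Finally, $\mathcal D_\omega$ is the product of \eqref{poles} for $G'=C_p$ and a negligible series which is positive at $u=q^{-1}$. This gives the assertions on the pole and on the number of extensions. \qed

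\end{document}
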